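\documentclass[11pt,oneside]{amsart}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
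\newtheorem{set}[theorem]{Setup}
\newtheorem{exmp}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{warning}[theorem]{Warning}

\title{Complete intersections from their minimal rational tangents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complex Fano manifold of Picard number one is a weighted complete intersection whenever its variety of minimal rational tangents at a general point is a smooth complete intersection of positive dimension. The weights and degrees are read off from the type of that variety, and no assumption is made on the index or on the fundamental linear system. As a consequence we prove a conjecture of Ionescu and Russo: a projective manifold is a complete intersection if the lines through a general point form an irreducible nondegenerate complete intersection. We also characterize intersections of quadrics, hypersurfaces of prime degree and double covers of projective space by their minimal rational tangents. The proof computes the ring of formal sections along the cone of minimal rational curves through a general point.
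\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Rational curves of minimal degree are a basic tool in the study of Fano manifolds. The tangent directions of such curves at a general point $x$ of a manifold $X$ form a projective variety $\cC_x\subset\PP(T_xX)$, the \emph{variety of minimal rational tangents}, or VMRT. A guiding principle in the work of Hwang and Mok is that, when $X$ has Picard number one, the projective geometry of $\cC_x$ governs that of $X$; see \cite{Hw01}.

The most familiar examples are complete intersections. Let $X\subset\PP^N$ be a smooth complete intersection of type $(d_1,\dots,d_r)$ with $\sum d_\alpha\le N-2$. Its minimal rational curves are lines. Expanding the equations at $x$ shows that $\cC_x$ is again a complete intersection, of type
\[
(2,\dots,d_1,\;2,\dots,d_2,\;\dots,\;2,\dots,d_r).
\]
Some weighted complete intersections behave in the same way. For a double cover of $\PP^n$ branched in degree $2m$, with $2\le m\le n-2$, Hwang-Kim \cite{HK13} showed that $\cC_x$ is a smooth complete intersection of type $(m+1,\dots,2m)$. This paper is about the converse.

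\subsection*{Recognition problems.}
Several classes of Fano manifolds of Picard number one are known to be determined by their VMRT. Cho-Miyaoka-Shepherd-Barron \cite{CMS} and Kebekus \cite{Ke2} characterized projective space, for which $\cC_x=\PP(T_xX)$. Mok \cite{Mok} and Hong-Hwang \cite{HH} treated the rational homogeneous spaces attached to long roots, using Cartan connections.

For complete intersections one meets the difficulty that $\cC_x$ may vary in moduli with $x$, so that there is no single local model. Hwang \cite{Hw13} settled the case of codimension one. He proved that a uniruled manifold of dimension at least four whose VMRT is a smooth hypersurface is birational to a finite quotient of an explicit rational variety, and is a quadric if its Picard number is one. In higher codimension, Fu-Hwang \cite{FH} proved local flatness for many types of complete intersections, assuming that $\cC_x$ does not vary in moduli. More recently, Li \cite{Li} showed under additional hypotheses that a Fano manifold with complete intersection VMRT is a quadric.

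\subsection*{The conjecture of Ionescu and Russo.}
The same question arises in connection with Hartshorne's conjecture on subvarieties of small codimension \cite{Ha74}. Let $X\subset\PP^N$ be an $n$-dimensional manifold covered by lines, and let $\cL_x\subset\PP^{n-1}$ be the variety of lines through a general point. Ionescu-Russo \cite{IR} proved Hartshorne's conjecture for manifolds cut out by quadrics by showing first that $\cL_x$ is a complete intersection, and then passing from $\cL_x$ to $X$. They conjectured that the second step is always possible \cite[Conjecture 3.7]{IR}: if $\cL_x$ is a smooth, irreducible and nondegenerate complete intersection, then $X$ should be a complete intersection.

They proved this when $X$ is cut out by quadrics and $n\ge\operatorname{codim}X+2$. They also showed that for $\dim\cL_x\ge(n-1)/2$ it would follow from Hartshorne's conjecture for Fano manifolds. We prove their conjecture in full (Theorem~\ref{thm:B}). It is deduced from an intrinsic statement, which does not involve an embedding of $X$ (Theorem~\ref{thm:A}).

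\subsection*{Formal sections along the cone of minimal curves.}
Suppose that $\cC_x$ is a smooth complete intersection of type $(b_1,\dots,b_c)$. The minimal curves through $x$ sweep out the image of the projective cone $C$ over $\cC_x$. The key observation is that $C\to X$ is an immersion, including at the vertex, and that its normal bundle is
\[
\oo_C(b_1-1)\oplus\dots\oplus\oo_C(b_c-1),
\]
regardless of how the VMRT varies near $x$. Line bundles on $C$ have no first cohomology, so the ring of sections on the formal neighbourhood of $C$ can be computed exactly. It is the coordinate ring of a weighted complete intersection $Y$, and it then remains to compare $Y$ with $X$.

Several parts of this argument have precedents. The cone of minimal curves through a point is the central object in \cite{CMS,Ke2}. The construction of a projective model from formal sections along a subvariety with ample normal bundle goes back to Hartshorne \cite{Ha68} and Gieseker \cite{Gi}. Lifting a presentation from a subvariety is the method of Mori \cite{Mori}, and split normal bundles were used to detect complete intersections by Faltings \cite{Fa}. Our comparison of $Y$ with $X$ follows the last step of the Cartan-Fubini extension theorem of Hwang-Mok \cite{HM01}.

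\subsection*{Outline of the paper.}
The results are stated in Section~\ref{sec:results}, and Section~\ref{sec:prelim} collects the facts we use about minimal rational curves and complete intersections. In Section~\ref{sec:model} we compute the conormal bundle of the cone and construct the model $Y$. Section~\ref{sec:compare} compares $Y$ with $X$. In Section~\ref{sec:appl} we deduce the conjecture of Ionescu and Russo and the recognition statements.

\section{The results}\label{sec:results}

We work over $\C$. Manifolds are connected, and $\PP(V)$ is the space of lines in $V$. A complete intersection in projective space has \emph{type} $(b_1,\dots,b_c)$ if its ideal is generated by a regular sequence of forms of these degrees. It is nondegenerate exactly when all $b_j\ge2$.

\subsection*{The structure theorem.}
Our main result describes the section ring of $X$ in terms of the equations of a single general VMRT.

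\begin{theorem}\label{thm:A}
Let $X$ be a Fano manifold of dimension $n$ and Picard number one, equipped with a family of minimal rational curves. Suppose that for general $x\in X$ the VMRT $\cC_x\subset\PP^{n-1}$ is a smooth complete intersection of positive dimension, defined by forms $F_1,\dots,F_c\in\C[u_1,\dots,u_n]$ of degrees $b_1,\dots,b_c$. Then all $b_j\ge2$, the ample generator $H$ of $\Pic X$ has degree one on the minimal rational curves, and
\begin{equation}\label{eq:model}
\bigoplus_{k\ge0}H^0(X,H^k)\;\cong\;\C[u_0,\dots,u_n,y_1,\dots,y_c]\Big/\Big(F_j-\sum_{l=1}^c y_lG_{jl}\Big)_{1\le j\le c}.
\end{equation}
Here $\deg u_i=1$, $\deg y_j=b_j-1$, and $G_{jl}$ is homogeneous of degree $b_j-b_l+1$. In particular, $X$ is a complete intersection of multidegree $(b_1,\dots,b_c)$ in
\[
\PP(1^{n+1},b_1-1,\dots,b_c-1).
\]
\end{theorem}

Without the assumption on the Picard number the conclusion holds up to a finite quotient and birational equivalence. This extends the main theorem of \cite{Hw13} to arbitrary codimension.

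\begin{theorem}\label{thm:C}
Let $X$ be a projective manifold with a family of minimal rational curves whose VMRT at a general point is a smooth nondegenerate complete intersection of positive dimension. Then $X$ is birational to $Y/\Gamma$, where $Y$ is the $\Proj$ of a domain as on the right-hand side of \eqref{eq:model}, and $\Gamma$ is a finite group of automorphisms of $Y$.
\end{theorem}

\subsection*{Manifolds covered by lines.}
For an embedded manifold all the additional variables in \eqref{eq:model} can be eliminated.

\begin{theorem}\label{thm:B}
Let $X\subset\PP^N$ be a projective manifold of dimension $n$ covered by lines. If the variety $\cL_x\subset\PP^{n-1}$ of lines through a general point is a smooth, irreducible and nondegenerate complete intersection, then $X$ is a complete intersection in $\PP^N$.
\end{theorem}

\subsection*{Recognition.}
The presentation \eqref{eq:model} need not be minimal. For several classical types the minimal presentation is forced.

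\begin{corollary}\label{cor:recog}
Let $X$ be as in Theorem~\ref{thm:A}. Then
\[
H^n=\prod_{j=1}^c\frac{b_j}{b_j-1},
\]
and the deformation type of $X$ depends only on $n$ and $(b_1,\dots,b_c)$. Moreover, the following hold.
\begin{enumerate}
\item If all $b_j$ are equal, then they equal $2$ and $X$ is a complete intersection of $c$ quadrics in $\PP^{n+c}$.
\item If the type is $(2,3,\dots,d)$ with $d$ prime, then $X$ is a hypersurface of degree $d$ in $\PP^{n+1}$.
\item If the type is $(m+1,\dots,2m)$ with $m\ge2$, then $X$ is a double cover of $\PP^n$ branched along a hypersurface of degree $2m$.
\end{enumerate}
\end{corollary}

\begin{remark}
Nondegeneracy cannot be dropped from Theorem~\ref{thm:B}, as scrolls show. The converse of Theorem~\ref{thm:A} fails in general: there are smooth weighted hypersurfaces whose tangent map is not an immersion \cite{HK15}.
\end{remark}

\section{Preliminaries}\label{sec:prelim}

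\subsection{Minimal rational curves}
We refer to \cite{Ko,Hw01} for the deformation theory of rational curves. Let $X$ be a projective manifold of dimension $n$. A \emph{family of minimal rational curves} is an irreducible component $\cK$ of the normalized space of rational curves on $X$ whose members through a general point form a nonempty proper family.

Let $\cH\subset\Hom(\PP^1,X)$ be the set of free morphisms which are normalizations of members of $\cK$. It is a smooth irreducible open subscheme, and the evaluation map $\cH\to X$, $f\mapsto f(0)$, is smooth. For general $x$ all members of $\cK$ through $x$ are free. If $\cH_x$ is the fibre of $\cH$ over $x$, then
\[
\cK_x=\cH_x/\operatorname{Aut}(\PP^1,0)
\]
is smooth and projective, of dimension $p=\deg f^*T_X-2$.

\begin{prop}[Kebekus \cite{Ke1}, Hwang-Mok \cite{HM04}]\label{prop:tangent}
For general $x\in X$, every $f\in\cH_x$ satisfies $f'(0)\ne0$. The tangent map
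\[
\tau_x:\cK_x\to\PP(T_xX),\qquad [f]\mapsto[f'(0)],
\]
is finite and birational onto its image $\cC_x$.
\end{prop}

\begin{lemma}\label{lem:standard}
Let $x$ be general and suppose that $\cC_x$ is smooth. Then $\tau_x:\cK_x\to\cC_x$ is an isomorphism, and for every $f\in\cH_x$ we have
\[
f^*T_X\cong\oo(2)\oplus\oo(1)^{\oplus p}\oplus\oo^{\oplus(n-1-p)}.
\]
The fibre at $0$ of the positive part $\oo(2)\oplus\oo(1)^{\oplus p}$ is the tangent space at $f'(0)$ to the affine cone over $\cC_x$.
\end{lemma}
\begin{proof}
A finite birational morphism onto a smooth variety is an isomorphism. Hence $f\mapsto f'(0)$ is a submersion from $\cH_x$ onto the punctured affine cone over $\cC_x$, which has dimension $p+1$. Write $f^*T_X=\bigoplus\oo(a_l)$ with $a_l\ge0$ and $\sum a_l=p+2$. The differential of our submersion sends a section of $f^*T_X$ vanishing at $0$ to its derivative at $0$. Its image is therefore the fibre at $0$ of $\bigoplus_{a_l>0}\oo(a_l)$. So exactly $p+1$ of the $a_l$ are positive, and both assertions follow.
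\end{proof}

The next result is only used to show that the VMRT in Theorem~\ref{thm:A} is nondegenerate.

\begin{prop}[Hwang-Mok \cite{HM98}; see {\cite[\S2]{Hw01}}]\label{prop:span}
Suppose that $\cC_x$ is irreducible for general $x$, and let $\PP(W_x)$ be its linear span. If the tangent lines of $\cC_x$ span $\PP(\wedge^2W_x)$, then the distribution $W$ is integrable. If $W$ is integrable and $X$ has Picard number one, then $W=T_X$.
\end{prop}

\subsection{Complete intersections}
We use the following standard facts.
\begin{enumerate}
\item[(a)] A complete intersection $V\subset\PP^m$ of positive dimension is connected, and its homogeneous coordinate ring is $\bigoplus_kH^0(V,\oo_V(k))$. If $\dim V\ge2$, then $H^1(V,\oo_V(k))=0$ for all $k\in\Z$.
\item[(b)] If a positively graded $\C$-algebra is a complete intersection, then the kernel of every graded surjection onto it from a positively graded polynomial ring is generated by a homogeneous regular sequence.
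\item[(c)] In a Noetherian ring, if the ideal of $s\times s$ minors of an $(r+s)\times s$ matrix is proper, then it has height at most $r+1$ \cite{EN}.
\item[(d)] Let $T$ be a closed subset of a variety $V$. Finite \'etale covers of $V\setminus T$ extend to finite \'etale covers of $V$ if $V$ is smooth and $\operatorname{codim}T\ge2$, and also if $V$ is a local complete intersection and $\operatorname{codim}T\ge3$ \cite[X.3.3, X.3.4]{SGA2}.
\end{enumerate}

\section{Construction of the weighted model}\label{sec:model}

In this section we attach to $X$ a weighted complete intersection $Y$ and a rational map $Y\dashrightarrow X$. We first show that the cone over the VMRT is immersed in $X$ and compute its conormal bundle. We then obtain $Y$ from the sections of a line bundle on the formal neighbourhood of the cone. The Picard number of $X$ plays no role here.

\begin{set}\label{setup}
Let $X$ be a projective manifold of dimension $n$ with a family of minimal rational curves whose VMRT at a general point is a smooth nondegenerate complete intersection of dimension $p\ge1$. Fix a general point $x$, put $c=n-1-p$, and write
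\[
Z=\cC_x=V(F_1,\dots,F_c)\subset\PP(T_xX)=\Proj\C[u_1,\dots,u_n],\qquad b_j=\deg F_j\ge2.
\]
We identify $\cK_x$ with $Z$ by Lemma~\ref{lem:standard}. Set
\[
B=\C[u_0,\dots,u_n]/(F_1,\dots,F_c),\qquad C=\Proj B\subset\PP^n.
\]
Thus $C$ is the projective cone over $Z$, with vertex $o=[1:0:\dots:0]$. It is a complete intersection of dimension $p+1\ge2$ which is smooth away from $o$. In particular it is normal and $B$ is a domain.
\end{set}

\subsection{The cone of minimal curves}
Let $\pi:U\to Z$ be the universal $\PP^1$-bundle and $\epsilon:U\to X$ the evaluation map. The marked points form a section $E\subset U$ which is contracted to $x$. By the definition of the tangent map, $d\epsilon$ identifies $N_{E/U}$ with the tautological subbundle $\oo_Z(-1)\subset T_xX\otimes\oo_Z$.

\begin{lemma}\label{lem:cone}
The variety $U$ is the blow-up of $C$ at $o$, with exceptional divisor $E$, and $\epsilon$ factors through a morphism $\iota:C\to X$. A line bundle on $C$ of degree $a$ on the rulings is isomorphic to $\oo_C(a)$.
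\end{lemma}
\begin{proof}
The complement $U\setminus E$ is a torsor over $Z$ under the line bundle $N_{E/U}^{\vee}=\oo_Z(1)$. Choose a very ample divisor $D\subset X$ not containing $x$. Then $\epsilon^*D$ is disjoint from $E$, so it is finite and flat over $Z$, of positive degree. Its fibrewise centre of mass is a section of the torsor. Hence $U$ is the projective completion of the total space of $\oo_Z(1)$, with $E$ as the section at infinity. This is the blow-up $\sigma:U\to C$ of the vertex. Since $C$ is normal we have $\sigma_*\oo_U=\oo_C$, and $\epsilon$ factors through $C$.

Let $L$ be a line bundle on $C$ of degree $a$ on the rulings. Then $\sigma^*(L(-a))$ is trivial on the fibres of $\pi$ and on the section $E$. It is therefore trivial, and so is its pushforward $L(-a)$.
\end{proof}

The splitting type of $\epsilon^*T_X$ is the same on all fibres of $\pi$, by Lemma~\ref{lem:standard}. The positive parts therefore form a subbundle
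\[
T^+\subset\epsilon^*T_X
\]
of rank $p+1$, namely the image of $\pi^*\pi_*(\epsilon^*T_X(-E))\otimes\oo_U(E)$.

\begin{lemma}\label{lem:immersion}
The morphism $\iota$ is injective on all Zariski tangent spaces of $C$. Over $C\setminus\{o\}=U\setminus E$ the image of $d\iota$ is $T^+$.
\end{lemma}
\begin{proof}
Consider a point of $U\setminus E$, given by $f\in\cH_x$ and $t\in\PP^1\setminus\{0\}$. The image of $d\epsilon$ at this point consists of the values at $t$ of the sections of $f^*T_X$ which vanish at $0$. This is the fibre of $T^+$. Its dimension is $p+1=\dim U$, so $d\epsilon$ is injective.

At the vertex, consider the pullback maps
\[
\mathfrak m_x/\mathfrak m_x^2\xrightarrow{\ \iota^*\ }\mathfrak m_o/\mathfrak m_o^2\xrightarrow{\ \sigma^*\ }H^0(E,N_{E/U}^\vee)=H^0(Z,\oo_Z(1)).
\]
The variety $Z$ is nondegenerate and linearly normal. Hence $\sigma^*$ is bijective, and so is the composite, which is the restriction of linear forms on $T_xX$ to $Z$. It follows that $\iota^*$ is bijective.
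\end{proof}

\subsection{The conormal bundle}
We do not know at this stage that $\iota$ is injective, so it is convenient to use the classical topology. By Lemma~\ref{lem:immersion}, $\iota$ is locally a closed embedding of analytic spaces. Put
\[
\cP=\iota^{-1}\oo_X^{\mathrm{an}},\qquad \cJ=\ker(\cP\twoheadrightarrow\oo_C^{\mathrm{an}}),\qquad \cN=\cJ/\cJ^2.
\]
Since $X$ is smooth and $C$ is a local complete intersection, $\cJ$ is locally generated by a regular sequence of length $c$. Therefore $\cN$ is locally free on all of $C$, and
\begin{equation}\label{eq:sym}
\bigoplus_{m\ge0}\cJ^m/\cJ^{m+1}=\Sym^\bullet\cN .
\end{equation}
We identify coherent algebraic and analytic sheaves on $C$, and their cohomology, by GAGA.

\begin{prop}\label{prop:conormal}
We have $\cN\cong\bigoplus_{j=1}^c\oo_C(1-b_j)$.
\end{prop}
\begin{proof}
The bundle $\epsilon^*T_X/T^+$ is trivial on the fibres of $\pi$. It is thus the pullback under $\pi$ of its restriction to $E\cong Z$. By Lemma~\ref{lem:standard}, this restriction is the quotient of $T_xX\otimes\oo_Z$ by the bundle of affine tangent spaces of $Z$, that is,
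\[
N_{Z/\PP(T_xX)}(-1)=\bigoplus_{j=1}^c\oo_Z(b_j-1).
\]
On $C\setminus\{o\}$ we have $\cN^\vee=\epsilon^*T_X/T^+$ by Lemma~\ref{lem:immersion}. On the same open set $\pi$ is the linear projection from $o$, so $\pi^*\oo_Z(1)=\oo_C(1)$. This gives the required isomorphism away from $o$. Both sides are locally free on the normal variety $C$, and $o$ has codimension at least two. Hence the isomorphism and its inverse extend across $o$.
\end{proof}

\begin{corollary}\label{cor:coh}
For all $m\ge0$ and $k\in\Z$ we have $H^1(C,\Sym^m\cN\otimes\oo_C(k))=0$, and
\[
\bigoplus_{m,k}H^0(C,\Sym^m\cN\otimes\oo_C(k))=B[y_1,\dots,y_c]
\]
is a polynomial ring over $B$, in which $y_j$ has bidegree $(m,k)=(1,b_j-1)$. In particular, the summands with $m>k$ vanish.
\end{corollary}
\begin{proof}
By Proposition~\ref{prop:conormal}, $\Sym^m\cN$ is a direct sum of line bundles $\oo_C(t)$ indexed by the monomials of degree $m$ in $c$ variables, all with $t\le-m$. Now apply (a).
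\end{proof}

\subsection{The ring of formal sections}
Fix a very ample line bundle $A$ on $X$, and let $a$ be its degree on the minimal rational curves. By Lemma~\ref{lem:cone} we may fix an isomorphism $\iota^*A\cong\oo_C(a)$.

\begin{lemma}\label{lem:root}
There is an invertible $\cP$-module $\cM$ with $\cM/\cJ\cM\cong\oo_C(1)$ and $\cM^{a}\cong\iota^{-1}A$.
\end{lemma}
\begin{proof}
Choose a small open cover of $C$ and local generators of $\oo_C(1)$, with transition functions $h_{\alpha\beta}$. Lift the $a$-th powers of these generators to local generators of $\iota^{-1}A$. The resulting transition functions $g_{\alpha\beta}$ are units of $\cP$ which restrict to $h_{\alpha\beta}^a$. At every point, the germ of $g_{\alpha\beta}$ has a unique $a$-th root restricting to $h_{\alpha\beta}$. By uniqueness these roots glue and form a cocycle, which defines $\cM$.
\end{proof}

\begin{defi}
The \emph{ring of formal sections} is
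\[
S=\bigoplus_{k\ge0}S_k,\qquad S_k=\varprojlim_m H^0(C,\cM^k/\cJ^m\cM^k).
\]
We let $S^{(m)}\subset S$ be the ideal of sections which vanish modulo $\cJ^m$. The \emph{weighted model} of $X$ at $x$ is $Y=\Proj S$.
\end{defi}

\begin{prop}\label{prop:ring}
The ring $S$ is a domain, and there is a presentation
\[
S=\C[u_0,\dots,u_n,y_1,\dots,y_c]/(g_1,\dots,g_c),\qquad g_j=F_j-\sum_{l=1}^cy_lG_{jl},
\]
where $\deg u_i=1$, $\deg y_j=b_j-1$, and $g_1,\dots,g_c$ is a homogeneous regular sequence of degrees $b_1,\dots,b_c$. Moreover $S^{(m)}=(y_1,\dots,y_c)^m$, and the associated graded ring of this filtration is $B[y_1,\dots,y_c]$.
\end{prop}
\begin{proof}
By \eqref{eq:sym} we have exact sequences
\[
0\to\Sym^m\cN\otimes\oo_C(k)\to\cM^k/\cJ^{m+1}\cM^k\to\cM^k/\cJ^m\cM^k\to0.
\]
They remain exact on global sections by Corollary~\ref{cor:coh}. So the transition maps in the definition of $S_k$ are surjective, and they are bijective for $m>k$. It follows that the filtration of each $S_k$ is finite and that
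\[
\gr S=B[y_1,\dots,y_c].
\]
In particular $S$ is a domain. Lift the generators of $\gr S$ to homogeneous elements $u_i\in S_1$ and $y_j\in S^{(1)}$. Since the filtration is finite in each degree, these elements generate $S$, and $S^{(m)}=(y_1,\dots,y_c)^m$.

The element $F_j(u_1,\dots,u_n)\in S$ vanishes on $C$. It therefore lies in $(y_1,\dots,y_c)$, which gives a relation $g_j$ of the stated form. In the polynomial ring $\C[u,y]$ the ideal
\[
(g_1,\dots,g_c,y_1,\dots,y_c)=(F_1,\dots,F_c,y_1,\dots,y_c)
\]
has height $2c$, so $g_1,\dots,g_c$ is a regular sequence. Hence $\C[u,y]/(g_1,\dots,g_c)$ has Hilbert series
\begin{equation}\label{eq:hilb}
\frac1{(1-t)^{n+1}}\prod_{j=1}^c\frac{1-t^{b_j}}{1-t^{b_j-1}}.
\end{equation}
This is also the Hilbert series of $B[y_1,\dots,y_c]$, and thus of $S$. The surjection from $\C[u,y]/(g_1,\dots,g_c)$ to $S$ is therefore an isomorphism.
\end{proof}

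Thus $Y$ is an integral projective variety of dimension $n$, and it contains $C$ as the subscheme $y_1=\dots=y_c=0$.

\subsection{The map from the model}
By Lemma~\ref{lem:root}, pulling back sections defines a ring homomorphism
\[
\bigoplus_{k\ge0}H^0(X,A^k)\to\bigoplus_{k\ge0}S_{ak}.
\]
Let $s_0,\dots,s_M\in S_a$ be the images of a basis of $H^0(X,A)$. They satisfy the equations of $X\subset\PP^M$ and have no common zero on $C$. Away from their common zeros they define a morphism $\phi$ from $Y$ to $X$, with $\phi|_C=\iota$.

\begin{defi}
We let $Y^\circ\subset Y$ be the open set of points at which some $u_i$ and some $s_l$ are nonzero, and at which $\phi$ is \'etale.
\end{defi}

The variety $Y^\circ$ is smooth, $\oo_Y(1)$ is invertible on it, and $\phi^*A=\oo_Y(a)$ there.

\begin{prop}\label{prop:etale}
We have $C\subset Y^\circ$ and $\dim(Y\setminus Y^\circ)\le n-3$.
\end{prop}
\begin{proof}
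Let $z\in C$ and choose $i$ with $u_i(z)\ne0$. Dividing formal sections by powers of $u_i$ gives a local homomorphism
\[
\psi:\widehat\oo_{Y,z}\to\widehat\oo_{X,\iota(z)}
\]
which sends the ideal of $C$ into the ideal generated by $\cJ$. By Proposition~\ref{prop:ring}, the associated graded rings of these two ideals are both $\widehat\oo_{C,z}[y_1,\dots,y_c]$, and $\psi$ induces the identity between them. Both rings are complete for these ideals, so $\psi$ is an isomorphism. By construction $\psi\circ\phi^*$ fixes every ratio of sections of $A$ which is regular at $\iota(z)$, and hence it is the identity. Therefore $\phi$ is \'etale at $z$.

The closed set $Y\setminus Y^\circ$ is now disjoint from the intersection of the $c$ ample divisors $y_j=0$. Its dimension is thus at most $c-1=n-p-2$.
\end{proof}

\begin{lemma}\label{lem:sections}
If $Y'\subset Y^\circ$ is open and $Y\setminus Y'$ has codimension at least two, then $H^0(Y',\oo_Y(k))=S_k$ for all $k\ge0$.
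\end{lemma}
\begin{proof}
The punctured affine cone over $Y'$ is the $\C^*$-torsor associated with $\oo_Y(-1)|_{Y'}$. Its complement in $\Spec S$ has codimension at least two. Since $S$ is Cohen-Macaulay, the ring of functions on this torsor is $S$. Now take the part of weight $k$.
\end{proof}

\section{Comparison with the model}\label{sec:compare}

In this section we prove Theorems~\ref{thm:A} and~\ref{thm:C}. The map $\phi:Y^\circ\to X$ is \'etale, but it need not be proper. We first show that it is a covering over a general minimal rational curve.

\subsection{Lifting minimal rational curves}
We remain in Setup~\ref{setup}. Let $\nu:\overline X\to X$ be the normalization of $X$ in the function field of $Y$, and let $\delta$ be its degree. By Zariski's main theorem $Y^\circ$ is an open subset of $\overline X$, on which $\nu=\phi$. Put
\[
X^\circ=X\setminus\nu(\overline X\setminus Y^\circ).
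\]
Then $\nu^{-1}(X^\circ)$ is contained in $Y^\circ$, and it is finite and \'etale of degree $\delta$ over $X^\circ$. Let $\cH'\subset\Hom(\PP^1,Y^\circ)$ be the open subscheme of those $g$ for which $\phi\circ g\in\cH$. It contains parametrizations of the rulings of $C$.

\begin{lemma}\label{lem:lift}
The scheme $\cH'$ is irreducible. A general $f\in\cH$ lifts to an element of $\cH'$ and has its image in $X^\circ$.
\end{lemma}
\begin{proof}
The map $\cH\to X$ is smooth, and its general fibre is irreducible because the general VMRT is. Hence $\cH\times_XY^\circ$ is irreducible. Consider
\[
\cH'\to\cH\times_XY^\circ,\qquad g\mapsto(\phi\circ g,\,g(0)).
\]
Since $\phi$ is \'etale, both sides are \'etale over $\cH$. The map is also injective, because two lifts of a connected curve along an \'etale separated morphism coincide as soon as they agree at one point. It is therefore an open immersion. Its source is nonempty, so $\cH'$ is irreducible, and its complement has dimension less than $\dim\cH$.

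A general $f\in\cH$ is not in the image of this complement, and satisfies $f(0)\in X^\circ$. Such an $f$ has a lift $g_\alpha:\PP^1\to Y^\circ$ through each of the $\delta$ points of $\nu^{-1}(f(0))$. For every $t\in\PP^1$ the points $g_1(t),\dots,g_\delta(t)$ are distinct. On the other hand, $X$ is normal, so every fibre of $\nu$ has at most $\delta$ points. Hence
\[
\nu^{-1}(f(t))=\{g_1(t),\dots,g_\delta(t)\}\subset Y^\circ,
\]
which means that $f(t)\in X^\circ$.
\end{proof}

\subsection{Picard number one}

\begin{prop}\label{prop:rho1}
In Setup~\ref{setup}, suppose that $X$ is a Fano manifold of Picard number one. Then the ample generator $H$ of $\Pic X$ has degree one on the minimal rational curves, and $\bigoplus_kH^0(X,H^k)\cong S$.
\end{prop}
\begin{proof}
Every prime divisor of $X$ meets every curve. By Lemma~\ref{lem:lift}, $X\setminus X^\circ$ therefore has codimension at least two. A Fano manifold is simply connected, so by (d) the connected \'etale cover $\nu^{-1}(X^\circ)\to X^\circ$ has degree one. Hence $\overline X=X$, and $Y^\circ=X^\circ$ is an open subset of $X$ with complement of codimension at least two.

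The line bundle $\oo_Y(1)|_{Y^\circ}$ extends to a line bundle $H$ on $X$. It has degree one on the rulings of $C$, so it is the ample generator of $\Pic X\cong\Z$. Finally, Proposition~\ref{prop:etale} and Lemma~\ref{lem:sections} give
\[
H^0(X,H^k)=H^0(Y^\circ,\oo_Y(k))=S_k,
\]
compatibly with multiplication.
\end{proof}

\subsection{Removing the nondegeneracy assumption}
Setup~\ref{setup} requires the VMRT to be nondegenerate. In Picard number one this is automatic.

\begin{lemma}\label{lem:nondeg}
Under the hypotheses of Theorem~\ref{thm:A}, the variety $\cC_x$ spans $\PP(T_xX)$.
\end{lemma}
\begin{proof}
Let $\PP(W)$ be the span of $\cC_x$. Then $\cC_x$ is an irreducible nondegenerate complete intersection in $\PP(W)$. Let $\omega$ be an alternating form on $W$ which vanishes on all tangent lines of $\cC_x$. The assignment $v\mapsto\omega(v,-)$ is then a section of $N^\vee_{\cC_x/\PP(W)}(2)$. This bundle is a sum of line bundles $\oo(2-b)$ with $b\ge2$, so its sections are the differentials of the quadrics containing $\cC_x$. Hence there is a symmetric form $Q$ with $\omega(v,-)=Q(v,-)$ for all $[v]\in\cC_x$, and so for all $v\in W$. It follows that $\omega=0$. The tangent lines therefore span $\PP(\wedge^2W)$, and Proposition~\ref{prop:span} applies.
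\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Lemma~\ref{lem:nondeg} we are in Setup~\ref{setup}. The theorem now follows from Propositions~\ref{prop:rho1} and~\ref{prop:ring}.
\end{proof}

\subsection{Arbitrary Picard number}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Put $Y'=\nu^{-1}(X^\circ)\subset Y^\circ$. We claim that $Y\setminus Y'$ contains no prime divisor $D$. By Lemma~\ref{lem:lift}, such a divisor is disjoint from some curve in $\cH'$. Since $\cH'$ is irreducible, the line bundle $\oo_{Y^\circ}(D)$ has degree zero on the rulings of $C$, and so it is trivial on $C$ by Lemma~\ref{lem:cone}. Let $m\ge0$ be maximal such that the canonical section of $\oo_{Y^\circ}(D)$ vanishes modulo the $m$-th power of the ideal of $C$. Its leading term is a nonzero section of $\Sym^m\cN$. By Corollary~\ref{cor:coh} we have $m=0$, and the section is a nonzero constant on $C$. Thus $D\cap C=\emptyset$. This is impossible, since $C$ is the intersection of $c$ ample divisors and $\dim D\ge c$.

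The affine cone $\Spec S$ is a contractible complete intersection. The complement in it of the punctured cone over $Y^\circ$ has codimension at least three. By (d), this punctured cone has no nontrivial connected finite \'etale cover, and hence neither has $Y^\circ$. By the claim and (d) again, the same is true of $Y'$. The cover $Y'\to X^\circ$ therefore coincides with its Galois closure. Its Galois group $\Gamma$ acts on
\[
\bigoplus_kH^0(Y',\phi^*A^k)=\bigoplus_kS_{ak},
\]
where we have used Lemma~\ref{lem:sections}. So the action extends to $Y$, and $Y/\Gamma$ contains $Y'/\Gamma=X^\circ$ as an open subset.
\end{proof}

\begin{exmp}
Let $c=1$ and $b=b_1\ge3$. Then $Y$ is the hypersurface $F=yG$ in $\PP(1^{n+1},b-1)$, where $G$ is a linear form in $u_0,\dots,u_n$. Since $Y$ is smooth at $o$, the variable $u_0$ occurs in $G$. After a change of coordinates the equation is $u_0y=F(u_1,\dots,u_n)$. Thus $Y$ is rational and depends only on $F$, in agreement with \cite{Hw13}.
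\end{exmp}

\section{Applications}\label{sec:appl}

In this section we shorten the presentation \eqref{eq:model}, first for embedded manifolds and then for special types. Throughout, we write $R=\bigoplus_kH^0(X,H^k)$. The complement of the vertex in $\Spec R$ is the $\C^*$-torsor of $H^{-1}$. In particular, it is smooth and $\C^*$ acts freely on it.

\subsection{Manifolds covered by lines}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We may assume that $X$ spans $\PP^N$. If $\cL_x$ is a point, then nondegeneracy gives $n=1$ and $X$ is a line. So assume that $\cL_x$ has positive dimension, and let $(b_1,\dots,b_c)$ be its type, with $c\le n-2$.

Since $\cL_x$ is irreducible, the lines through a general point belong to a single irreducible proper family. This is a family of minimal rational curves with VMRT $\cL_x$. Consider the rational quotient of $X$ by chains of these lines \cite[IV.4.16]{Ko}. Its fibre through a general point $x$ is smooth at $x$ and contains the lines through $x$, whose directions span $T_xX$. The fibre is therefore all of $X$. Hence every curve in $X$ is numerically a multiple of a line \cite[IV.3.13.3]{Ko}, and $X$ is a Fano manifold of Picard number one.

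Theorem~\ref{thm:A} now applies, with $H=\oo_X(1)$. It shows that $R$ is a complete intersection and that $\dim R_1\le n+1+c$. The codimension $r=N-n$ therefore satisfies
\[
r\le c\le n-2.
\]

Let $P$ be the homogeneous coordinate ring of $\PP^N$, and choose a minimal set $z_1,\dots,z_s$ of homogeneous generators of $R$ as a $P$-algebra. By (b) we can write
\[
R=P[z_1,\dots,z_s]/(h_1,\dots,h_{r+s})
\]
with $h_\alpha$ homogeneous. Suppose that $s\ge1$, and consider the $(r+s)\times s$ matrix $(\partial h_\alpha/\partial z_\beta)$, which presents $\Omega_{R/P}$. By minimality no $h_\alpha$ contains a nonzero constant multiple of some $z_\beta$ as a term. So the matrix vanishes at the vertex of $\Spec R$. Away from the vertex, $\Spec R$ is the punctured affine cone over $X$, which is embedded in $\Spec P$. There the matrix has rank $s$. The ideal of its maximal minors thus has height $\dim R=n+1$. This contradicts (c), since $r+1<n+1$.

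We conclude that $s=0$, so that the ideal of $X$ in $P$ is generated by $r$ forms.
\end{proof}

\begin{remark}
Let $X\subset\PP^N$ be a Fano manifold with $\Pic X$ generated by $\oo_X(1)$ and of index at least $(2n+5)/3$. Then $\cL_x$ is smooth, irreducible and nondegenerate, and its dimension is more than twice its codimension. In \cite[Proposition 3.6]{IR} it is shown that $X$ is a complete intersection provided Hartshorne's conjecture holds both for $\cL_x$ and for Fano manifolds. Theorem~\ref{thm:B} removes the second assumption. The first one remains in general, but by \cite[Theorem 3.8]{IR} it is satisfied when $\cL_x$ is cut out scheme-theoretically by quadrics.
\end{remark}

\subsection{Recognition of classical Fano manifolds}
Suppose that one of the equations in \eqref{eq:model} contains a nonzero constant multiple of a variable as a term. Then we may eliminate that variable together with that equation, and the two have the same degree. Repeating this, we reach a presentation of $R$ in which no equation has such a term. We call it \emph{minimal}.

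\begin{lemma}\label{lem:weight}
Let $w\ge2$ be the degree of a variable $y$ in a minimal presentation of $R$. Then some equation contains a monomial $y^l$ with $l\ge2$. In particular, the degree of that equation is a proper multiple of $w$.
\end{lemma}
\begin{proof}
The point with $y=1$ and all other coordinates zero is fixed by the $w$-th roots of unity, so it does not lie on $\Spec R$. Some equation therefore contains a power of $y$. By minimality the exponent is at least two.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:recog}]
The formula for $H^n$ is read off from the Hilbert series \eqref{eq:hilb}. Next, consider the vector space of tuples of homogeneous polynomials of degrees $b_1,\dots,b_c$ in the variables of \eqref{eq:model}. The tuples whose zero scheme away from the origin is smooth of codimension $c$, with free $\C^*$-action, form a Zariski open subset. The quotients form a smooth projective family over this connected base. By Theorem~\ref{thm:A} it contains every $X$ of the given dimension and type.

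(1) If all $b_j$ equal $b$, the presentation \eqref{eq:model} is minimal. For $b\ge3$ the number $b-1$ does not divide $b$, contrary to Lemma~\ref{lem:weight}. So $b=2$ and all variables have degree one.

(2) A minimal presentation has $n+2$ variables of degree one and one equation of degree $d$. In addition it has one variable and one equation of degree $w$ for each $w$ in some subset $\Sigma\subset\{2,\dots,d-1\}$. If $\Sigma$ is nonempty, Lemma~\ref{lem:weight} shows that its largest element divides $d$. Since $d$ is prime, $\Sigma$ is empty.

(3) A minimal presentation has $n+1$ variables of degree one, a variable $y$ of degree $m$ and an equation of degree $2m$. In addition it has one variable and one equation of degree $w$ for each $w$ in some subset $\Sigma\subset\{m+1,\dots,2m-1\}$. All equations have degree at most $2m$, so $\Sigma$ is empty by Lemma~\ref{lem:weight}. By the same lemma the remaining equation contains $y^2$. Completing the square brings it to the form $y^2=G(u_0,\dots,u_n)$.
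\end{proof}

\begin{warning}
Part (2) fails for composite $d$, as Mori's examples \cite{Mori} show. Let $d=wl$ with $w,l\ge2$ and $d\le n-1$, and let $X\subset\PP(1^{n+2},w)$ be given by
\[
F(u)=0,\qquad y^l=G(u),
\]
with $F$ and $G$ general of degrees $w$ and $d$. A curve of degree one through a general point has the form $(u+tv,\,y(t))$ with $\deg y(t)\le w$. The first equation imposes conditions of degrees $1,\dots,w$ on $v$, and the linear one defines the tangent space. In the second equation the coefficients of $t,\dots,t^w$ determine $y(t)$, and the remaining ones impose conditions of degrees $w+1,\dots,d$. So the VMRT has type $(2,\dots,d)$, although $H$ is not very ample.
\end{warning}

\end{document}
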